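\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Lipschitz multijoints and the Brascamp--Lieb inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $(L_j,p_j)_{j=1}^m$ be a simple Brascamp--Lieb datum on $\rr^d$. We prove that the Brascamp--Lieb inequality survives, with an arbitrarily small loss in the constant, when each $f_j\circ L_j$ is replaced by a sum of any number of functions $f\circ\Phi$ for which $\Phi-L_j$ has small Lipschitz constant. For simple data this gives the endpoint Kakeya and multijoints inequalities for Lipschitz graphs of any dimension, and the nonlinear Brascamp--Lieb inequality for $C^1$ maps. It follows that the multijoint colouring theorem holds for Lipschitz curves close to any $d+1$ prescribed directions in general position. This number of colours is optimal when $d\geq3$.
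\end{abstract}
\maketitle

\section{Introduction}
\noindent
Let $d\geq2$, and for $1\leq j\leq m$ let $p_j>0$ and let $L_j:\rr^d\to\rr^{d_j}$ be a linear surjection with $d_j\geq1$. The datum $(L_j,p_j)_{j=1}^m$ is called \emph{simple} if
$$\sum_j p_jd_j=d\qquad\text{and}\qquad \sum_jp_j\dim L_jW>\dim W$$
for every subspace $W$ other than $\{0\}$ and $\rr^d$. For such a datum the best constant $\BL$ in the Brascamp--Lieb inequality
\begin{equation}\label{BL}
\int_{\rr^d}\prod_j(f_j\circ L_j)^{p_j}\leq \BL\prod_j\Big(\int f_j\Big)^{p_j},\qquad f_j\geq0,
\end{equation}
is finite \cite{BCCT}.

\medskip
\noindent
We think of $j$ as a colour. Estimates of Kakeya and multijoints type are versions of \eqref{BL} with many maps of each colour, and nonlinear Brascamp--Lieb inequalities are versions in which the maps are curved. Our main result allows both changes at once, and asks for no regularity beyond a Lipschitz bound.

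\begin{thm}\label{thmmain}
Let $(L_j,p_j)_{j=1}^m$ be simple and let $\eps>0$. There is a $\delta>0$, depending only on the datum and on $\eps$, with the following property. For any finite collections of maps $\Phi_{j,i}:\rr^d\to\rr^{d_j}$ with $\Lip(\Phi_{j,i}-L_j)\leq\delta$, and any non-negative integrable Borel functions $f_{j,i}$ on $\rr^{d_j}$,
$$\int_{\rr^d}\prod_{j=1}^m\Big(\sum_i f_{j,i}\circ\Phi_{j,i}\Big)^{p_j}\leq(1+\eps)\,\BL\,\prod_{j=1}^m\Big(\sum_i\int f_{j,i}\Big)^{p_j}.$$
\end{thm}

\noindent
Let $V_j=\ker L_j$ and let $\pi_j$ be the orthogonal projection onto $H_j=V_j^\perp$. A \emph{$\delta$-sheet of colour $j$} is a set $\gamma=\{v+g(v):v\in V_j\}$, where $g:V_j\to H_j$ is $\delta$-Lipschitz. When $V_j$ is a line we call it a \emph{$\delta$-curve}. If the members of a finite collection $\Gamma_j$ of sheets carry weights $w(\gamma)\geq0$, we write $w(\Gamma_j)$ for the total weight.

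\begin{thm}\label{thmjoints}
For every simple datum there is a $\delta>0$ such that, whenever $\Gamma_j$ is a finite weighted collection of $\delta$-sheets of colour $j$ for each $j$,
$$\sum_{x\in\rr^d}\ \prod_{j=1}^m\Big(\sum_{\gamma\in\Gamma_j:\,x\in\gamma}w(\gamma)\Big)^{p_j}\leq\prod_{j=1}^m w(\Gamma_j)^{p_j}.$$
In particular at most $\prod_j|\Gamma_j|^{p_j}$ points lie on a sheet of every colour.
\end{thm}

\begin{thm}\label{thmcolour}
Let $e_1,\dots,e_{d+1}$ be unit vectors in $\rr^d$, any $d$ of which are linearly independent, and let $V_j=\rr e_j$. There is a $\delta>0$ such that the following hold for every non-empty finite set $J\subset\rr^d$.
\begin{enumerate}
\item[(a)] $J$ can be covered by at most $d|J|^{1/d}$ graphs of $\delta^{-1}$-Lipschitz functions $H_j\to V_j$, $1\leq j\leq d+1$, one of which contains at least $|J|^{1-1/d}$ points of $J$.
\item[(b)] There is a colouring $\kappa:J\to\{1,\dots,d+1\}$ such that for every $j$ and every $\delta$-curve $\gamma$ of colour $j$,
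$$|\{x\in J\cap\gamma:\kappa(x)=j\}|\leq d|J|^{1/d}.$$
\item[(c)] For every $M:J\to[0,\infty)$ there are $S_j:J\to[0,\infty)$ such that for every $j$ and every $\delta$-curve $\gamma$ of colour $j$,
$$M\leq\Big(\prod_{i=1}^{d+1}S_i\Big)^{1/(d+1)}\qquad\text{and}\qquad\sum_{x\in J\cap\gamma}S_j(x)\leq\|M\|_d.$$
\end{enumerate}
\end{thm}

\begin{remark}
The sheet defined by $g$ is the zero set of $\Phi(x)=\pi_jx-g(x-\pi_jx)$. Apply Theorem~\ref{thmmain} to the simple datum $(\pi_j,p_j)$ and to these maps, taking each $f_{j,i}$ to be a multiple of the characteristic function of the ball of radius $2$. Writing $\gamma^r$ for the closed $r$-neighbourhood of $\gamma$, we obtain the endpoint Kakeya inequality
\begin{equation}\label{tubes}
\int_{\rr^d}\prod_j\Big(\sum_{\gamma\in\Gamma_j}w(\gamma)\chi_{\gamma^1}\Big)^{p_j}\leq C\prod_jw(\Gamma_j)^{p_j}.
\end{equation}
\end{remark}

\begin{remark}\label{remC1}
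Suppose that $\Phi_j$ is $C^1$ near $0$ with derivative $L_j$ at $0$. Then $\Phi_j-L_j$ is $\delta$-Lipschitz on a small ball $U$ about $0$, and it extends to $\rr^d$ by Kirszbraun's theorem. Hence, if the datum is simple,
$$\int_U\prod_j(f_j\circ\Phi_j)^{p_j}\leq(1+\eps)\,\BL\prod_j\Big(\int f_j\Big)^{p_j}.$$
\end{remark}

\begin{remark}\label{remsharp}
When $d\geq3$, Theorem~\ref{thmcolour} fails with $d$ colours, however small $\delta$ is and whatever constants are allowed. This is due to Alberti, Cs\"ornyei and Preiss, as reported in \cite{Mat2}; we include an example for convenience. If the $d$ directions lie in a hyperplane, a grid in that hyperplane will do, so we may take them to be the coordinate directions. Fix $L\geq1$, and let $\alpha_j(X)$ be the largest number of points of $X$ on an $L$-Lipschitz graph over $\{x_j=0\}$. Put $t=1/(2L)$ and
$$X_\pm=\{(x,y)\in[0,R]^2:y\mp tx\in\mathbb Z,\ x\pm ty\in\mathbb Z\},\qquad X=(X_+\times\{2L\})\cup(X_-\times\{0\}).$$
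Then $|X|=(2+o(1))(1+t^2)R^2$ as $R\to\infty$. On a graph $z=g(x,y)$, points of different layers are at horizontal distance at least $2$, so their lattice cells do not overlap and $\alpha_3\leq(1+t^2)(R+2)^2$. On a graph $x=g(y,z)$, each point of $X$ gives an integer value of one of the strictly increasing functions $y-tg(y,2L)$ and $y+tg(y,0)$. Their increments over $[0,R]$ add up to at most $2R+2L$. So $\alpha_1\leq2R+2L+2$, and likewise for $\alpha_2$. For large $R$ we get $\alpha_1\alpha_2\alpha_3<|X|^2$, and placing $X$ in $\rr^d$ we have $\prod_{j=1}^d\alpha_j(X)<|X|^{d-1}$.

\medskip
\noindent
Failure of the Lipschitz condition for a pair of points is an open condition, so $\alpha_j(X+sX')\leq\alpha_j(X)\alpha_j(X')$ for small $s>0$. Forming such sums repeatedly, using each cyclic permutation of the coordinates equally often, we obtain a $c>0$ and arbitrarily large sets $J$ with $\max_j\alpha_j(J)\leq|J|^{1-1/d-c}$. This rules out (a), and also (b), since a partially ordered set with no chain of more than $k$ elements is a union of $k$ antichains. By the deductions in Section~\ref{seccons}, Theorems~\ref{thmmain} and~\ref{thmjoints} fail with any constant for the Loomis--Whitney datum in dimension $d\geq3$. Thus simplicity cannot be weakened to finiteness of $\BL$.
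\end{remark}

\bigskip
\noindent
Our starting point is the theorem of Carbery and Valdimarsson \cite{CV}, that a set $J$ of multijoints of $d$ generic families of lines can be $d$-coloured with $O(|J|^{1/d})$ points of colour $j$ on each line of colour $j$. It was intended as a step towards the multijoints inequality and towards a factorisation like that in Theorem~\ref{thmcolour}(c). For lines over any field these have since been obtained, by Zhang \cite{Z2} and by Carbery and Tang \cite{CT,Tang} respectively, and Tidor, Yu and Zhao \cite{TYZ} have extended the former to algebraic varieties. The continuous counterparts are Guth's endpoint form \cite{G1} of the multilinear Kakeya inequality \cite{BCT} and its extensions to general data by Zhang \cite{Z1} and Zorin-Kranich \cite{ZK}. All these endpoint results use the polynomial method, which is not available for us because a Lipschitz curve can cross a hyperplane any number of times.

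\medskip
\noindent
Induction on scales is more flexible, but it incurs an error at every scale. Guth \cite{G2}, drawing on work of Cs\"ornyei and Jones, proved the multilinear Kakeya inequality for $\delta$-curves with a loss of $S^\eps$ on cubes of side $S$; see also \cite{BBFL} for general data and \cite{Tao} for smooth curves away from the endpoint. For a single smooth map of each colour the errors can be made summable. In this way Bennett, Bez, Buschenhenke, Cowling and Flock \cite{BBBCF} proved the inequality of Remark~\ref{remC1} for $C^2$ maps and all data with $\BL<\infty$, the simple case having come first in \cite{BBBF}.\footnote{For results at lower regularity with a single map of each colour and data of Loomis--Whitney type, which are not simple, see \cite{KS} and \cite{CHV}.} A Lipschitz hypothesis is invariant under dilation, so there is no such decay, and Remark~\ref{remsharp} shows that the errors can really accumulate. Theorem~\ref{thmmain} says that for simple data they do not.

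\medskip
\noindent
In the plane, two colours suffice in Theorem~\ref{thmcolour}(a), by the Erd\H{o}s--Szekeres lemma on monotone subsequences. This is the basis of the theory of planar null sets in \cite{ACP}. Matou\v{s}ek \cite{Mat1} asked whether the $d$ coordinate directions suffice in $\rr^d$, with a view to Laczkovich's problem on Lipschitz maps onto cubes, which G\'asp\'ar \cite{Ga} has recently solved. Although the answer to Matou\v{s}ek's question is no, Theorem~\ref{thmcolour} shows that it becomes yes once the single direction $(1,\dots,1)$ is added.

\medskip
\noindent
Finally we describe the method. We fix the sheets and optimise over their weights. If the resulting constant exceeds $(1+\eps)\BL$, then the extremiser looks like a Gaussian at its own scale, and so looks constant at a somewhat smaller one. From there we follow a Brownian path down through the scales until the configuration stops looking constant. The errors made on the way are controlled by the quadratic variation of a martingale of size $O(\delta)$, so their total is small however many scales are crossed. On the other hand, simplicity forces any departure from constancy to cost a definite amount, which an extremiser cannot afford. The heat-flow identity \eqref{heat}, in the linear case, is that of \cite{CLL} and \cite{BCCT}, and the equality case which we use goes back to those papers. Localisation by Gaussians is an idea of Ball which is central to \cite{BBBF,BBBCF}. A proof of \eqref{BL} by Brownian motion is in \cite{Le}, and our treatment of the extremiser is in the spirit of Lions's concentration-compactness method.

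\section{Proof of Theorem~\ref{thmmain}}
\noindent
By \cite{BCCT}, invertible linear changes of variables in $\rr^d$ and in the targets turn a simple datum into a \emph{geometric} one, that is, one with $L_j=\pi_j:\rr^d\to H_j$ and
\begin{equation}\label{geom}
\sum_jp_j\pi_j=I,
\end{equation}
and geometric data have $\BL=1$. These changes affect Theorem~\ref{thmmain} only through the value of $\delta$, so we assume \eqref{geom} throughout this section. In particular $p_j\leq1$. Constants $C$ and $c$ depend only on the datum unless indicated otherwise.

\medskip
\noindent
For a sheet $\gamma$ of colour $j$, let $\sigma_\gamma$ be the image of Lebesgue measure on $V_j$ under $v\mapsto v+g(v)$. Fix a smooth probability density $\varphi$ supported in the unit ball of $\rr^d$ and let $\varphi_r=r^{-d}\varphi(\cdot/r)$. A \emph{configuration} consists of a radius $r>0$ and a finite collection $\Gamma_j$ of $\delta$-sheets of each colour $j$. Given weights $w$, we put
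$$F_j=\sum_{\gamma\in\Gamma_j}w(\gamma)\,\varphi_r*\sigma_\gamma .$$
The function $\varphi_r*\sigma_\gamma$ is supported in $\gamma^r$, which we call a \emph{tube}. Theorem~\ref{thmmain} reduces to the following statement.

\begin{thm}\label{thmcore}
For every $\eps>0$ there is a $\delta>0$ such that every weighted configuration of $\delta$-sheets satisfies
$$\int_{\rr^d}\prod_jF_j^{p_j}\leq(1+\eps)\prod_jw(\Gamma_j)^{p_j}.$$
\end{thm}

\noindent
To see the reduction, suppose that $\Lip(\Phi-\pi_j)\leq\delta\leq1/2$. For each $v\in V_j$ the map $h\mapsto\Phi(v+h)$ is a bijection of $H_j$ with a $(1-\delta)^{-1}$-Lipschitz inverse, and each level set $\gamma_z=\Phi^{-1}(z)$ is a $2\delta$-sheet. Changing variables in $h$ gives the inequality of measures
$$(f\circ\Phi)\,dx\leq(1-\delta)^{-d_j}\int_{H_j}f(z)\,\sigma_{\gamma_z}\,dz.$$
Convolve with $\varphi_r$. Since $z\mapsto\varphi_r*\sigma_{\gamma_z}(x)$ is bounded and continuous, the right-hand side becomes a pointwise limit of finite sums $\sum w(\gamma)\varphi_r*\sigma_\gamma$ of total weight $(1-\delta)^{-d_j}\int f$. We apply Theorem~\ref{thmcore} and Fatou's lemma, and then let $r\to0$ and use Fatou's lemma again. This gives Theorem~\ref{thmmain} with constant $(1+\eps)(1-\delta)^{-d}$, which suffices.

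\medskip
\noindent
We turn to the proof of Theorem~\ref{thmcore}. For a configuration, let $K$ be the least constant such that $\int\prod_jF_j^{p_j}\leq K\prod_jw(\Gamma_j)^{p_j}$ for all weights. On a tube of colour $j$ the quantity $|\pi_jx|-\delta|x|$ is bounded above. So by \eqref{geom}, if $\delta$ is small, the integrand is supported in a compact set independent of the weights. Hence $K$ is finite, and it is attained by weights with $w(\Gamma_j)=1$ for all $j$.

\medskip
\noindent
Let $P_t=e^{t\Delta/2}$. To a weighted configuration with $K>0$ we attach the measure and the functions
$$\mu=K^{-1}\prod_jF_j^{p_j}\,dx,\qquad u(t,\cdot)=P_t\mu,\qquad f_j(t,\cdot)=P_tF_j,\qquad G=\prod_jf_j^{p_j}.$$
If $y\in\rr^d$ and $s,c_j>0$, the functions $c_jF_j(y+sx)$ come from a weighted configuration with sheets $(\gamma-y)/s$ and radius $r/s$. We call this a \emph{rescaling}. It has the same $\delta$, and the same $K$ because $\sum p_jd_j=d$. It replaces $f_j(t,x)$ by $c_jf_j(s^2t,y+sx)$, and acts in the same way on $u$ and $G$ with the factor $\prod c_j^{p_j}$.

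\medskip
\noindent
Suppose that Theorem~\ref{thmcore} fails for some $\eps>0$, which is fixed from now on. Call a sequence of weighted configurations \emph{bad} if along it $\delta\to0$, $r\leq1$ and $K\geq1+\eps$. We suppress the index of the sequence, and $o(1)$ refers to the limit along it. The following two claims give a contradiction.

\begin{claim}\label{claim1}
For every $\theta>0$ there is a bad sequence along which $r\to0$, the total weights $w(\Gamma_j)$ are bounded, and for each $j$
$$f_j(1,0)=1,\qquad|\nabla f_j(1,0)|^2+|\nabla^2f_j(1,0)|^2\leq\theta^2,\qquad u(1,0)=1+o(1).$$
\end{claim}

\begin{claim}\label{claim2}
If $\theta$ is small enough, there is no such sequence.
\end{claim}

\noindent
Here $\nabla$ acts in the space variables, and tensors carry the Euclidean norm.

\subsection{Localisation and limits}
Let $\psi_1,\dots,\psi_m$ be bounded non-negative Borel functions. The definition of $K$, applied to the weights $w(\gamma)\sup_{\gamma^r}\psi_j$, gives
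\begin{equation}\label{loc}
\int\prod_j\psi_j^{p_j}\,d\mu\leq\prod_j\Big(\sum_{\gamma\in\Gamma_j}w(\gamma)\sup_{\gamma^r}\psi_j\Big)^{p_j}.
\end{equation}
In particular, if $w_j(E)$ denotes the total weight of the tubes of colour $j$ which meet a Borel set $E$, then
\begin{equation}\label{locset}
\mu(E)\leq\prod_jw_j(E)^{p_j}.
\end{equation}
To control behaviour at infinity we use
$$\Theta(t,y)=\sum_jt^{-d/2}\int\Big(1+\frac{|x-y|^2}{t}\Big)^{-d}F_j(x)\,dx.$$

\begin{lem}\label{lemlimit}
A bad sequence with $\Theta(1,0)$ bounded has a subsequence along which $r\to\bar r$, and $F_j\,dx\to\bar\lambda_j$ and $\mu\to\bar\mu$ vaguely. The limit measures have polynomial growth, and $\bar\lambda_j$ is invariant under translation by $V_j$. The functions $f_j$ and $u$ converge pointwise on $(0,\infty)\times\rr^d$, with all their space derivatives, to $\bar f_j=P_t\bar\lambda_j$ and $\bar u=P_t\bar\mu$. With $\bar G=\prod_j\bar f_j^{\,p_j}$ we have
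$$\bar u\leq\bar G\quad\text{if }\bar r=0,\qquad\qquad\bar u\leq(1+\eps)^{-1}\bar G\quad\text{if }\bar r>0.$$
\end{lem}

\begin{proof}
Let $B_R$ be the closed ball of radius $R\geq1$ about $0$. By hypothesis $\int_{B_R}F_j=O(R^{2d})$ uniformly along the sequence. If $\gamma^r$ meets $B_R$ then $\int_{B_{R+4}}\varphi_r*\sigma_\gamma\geq c$. Thus $w_j(B_R)=O(R^{2d})$, and $\mu(B_R)=O(R^C)$ by \eqref{locset}. These uniform bounds give the vague limits and the convergence of the heat extensions.

\medskip
\noindent
Let $z_\gamma=g(0)$ be the point where $\gamma$ meets $H_j$. We may assume that the measures on $H_j$ which put mass $w(\gamma)$ at $z_\gamma$ converge vaguely, to $\nu_j$ say. As $\delta\to0$, the sheets approach the planes $z_\gamma+V_j$ uniformly on bounded sets. So $\sum w(\gamma)\sigma_\gamma$ converges vaguely to the product of $\nu_j$ with Lebesgue measure on $V_j$. The measure $\bar\lambda_j$ is this product if $\bar r=0$, and its convolution with $\varphi_{\bar r}$ otherwise.

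\medskip
\noindent
Suppose that $\bar r=0$. Take non-negative $\zeta_j\in C_c(H_j)$, and a ball $D$ containing the support of $\prod(\zeta_j\circ\pi_j)^{p_j}$. On $\gamma^r\cap D$ we have $|\pi_jx-z_\gamma|=o(1)$ uniformly in $\gamma$. So \eqref{loc} with $\psi_j=\chi_D\cdot(\zeta_j\circ\pi_j)$ gives in the limit
$$\int\prod_j(\zeta_j\circ\pi_j)^{p_j}\,d\bar\mu\leq\prod_j\Big(\int\zeta_j\,d\nu_j\Big)^{p_j}.$$
By monotone convergence we may take $\zeta_j$ to be the heat kernel of $H_j$ at time $t$, centred at $\pi_jy$. By \eqref{geom} the integrand on the left is then the heat kernel of $\rr^d$ centred at $y$, and we obtain $\bar u(t,y)\leq\bar G(t,y)$.

\medskip
\noindent
If $\bar r>0$ then $F_j$ converges locally uniformly to the density $\bar F_j$ of $\bar\lambda_j$, which is a function of $\pi_jx$. Hence $\bar\mu\leq(1+\eps)^{-1}\prod\bar F_j^{p_j}dx$. We factorise the heat kernel as before and apply \eqref{BL}.
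\end{proof}

\subsection{The case of equality}
For any positive solutions $f_j$ of $\partial_tf=\frac12\Delta f$, with $G=\prod f_j^{p_j}$, write
$$a_j=\nabla\log f_j,\qquad a=\sum_jp_ja_j=\nabla\log G,\qquad q_j=a_j-\pi_ja.$$
Differentiating, we find that $(\partial_t-\frac12\Delta)G=\frac12G\,(\sum p_j|a_j|^2-|a|^2)$. Expanding $|q_j|^2$ and using \eqref{geom} turns this into
\begin{equation}\label{heat}
(\partial_t-\tfrac12\Delta)G=\tfrac12G\sum_jp_j|q_j|^2-G\sum_jp_j(a_j-\pi_ja_j)\cdot a.
\end{equation}

\begin{lem}\label{lemequal}
In the situation of Lemma~\ref{lemlimit}, suppose that $\bar u(1,0)=\bar G(1,0)>0$. Then $\bar r=0$, and on $(0,1]\times\rr^d$ we have $\bar u=\bar G$ and $\nabla\log\bar f_j=\pi_j\nabla\log\bar G$ for all $j$.
\end{lem}

\begin{proof}
The first assertion is immediate from Lemma~\ref{lemlimit}. The functions $\bar f_j$ are positive and $V_j$-invariant, so for them the last sum in \eqref{heat} vanishes. Therefore $\bar G-\bar u$ is a non-negative supersolution of the heat equation which vanishes at $(1,0)$. By the strong maximum principle it vanishes for all $t\leq1$, and \eqref{heat} gives the rest.
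\end{proof}

\begin{lem}\label{lemalg}
Let $h_1,\dots,h_m$ be smooth functions on $\rr^d$, and put $h=\sum p_jh_j$ and $b_j=\nabla h_j-\pi_j\nabla h$. If all the $b_j$ vanish identically then $\nabla^2h$ is a constant multiple of $I$. In general we have, at every point,
$$\sum_j|\nabla^3h_j|^2\leq C\sum_j|\nabla^2b_j|^2.$$
\end{lem}

\begin{proof}
If $b_j\equiv0$ then $\pi_j\nabla^2h=\nabla^2h_j$ is symmetric, so $\nabla^2h(x)$ commutes with $\pi_j$. An eigenspace $W$ of $\nabla^2h(x)$ is then invariant under every $\pi_j$, and taking the trace of \eqref{geom} on $W$ gives $\sum p_j\dim\pi_jW=\dim W$. By simplicity $W=\rr^d$, so $\nabla^2h(x)=\rho(x)I$. For each $i$, choosing $k\neq i$, we have $\partial_i\rho=\partial_k(\partial_i\partial_kh)=0$.

\medskip
\noindent
Both sides of the inequality are non-negative quadratic forms in the tensors $\nabla^3h_j(x)$, so it is enough to show that the right-hand one is definite. If it vanishes, replace the $h_j$ by the homogeneous cubics with the same third derivatives. Then the $b_j$ are homogeneous quadratics with $\nabla^2b_j=0$, and so they vanish. By the first part the cubic $h$ is zero, and then $\nabla h_j=\pi_j\nabla h=0$.
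\end{proof}

\subsection{Establishing Claim~\ref{claim1}}
Since the theorem fails, there is a sequence of configurations with $\delta\to0$ and $K\geq1+\eps$. We give them extremal weights with $w(\Gamma_j)=1$, so that $\mu$ is a probability measure. Let $\omega(R)=\mu(\rr^d\setminus B_R)$. We first show that there are $A,C_0>1$ and $c_0>0$, depending only on the datum, such that for small $\delta$
\begin{equation}\label{tail}
\omega(AR)\leq C_0\,\omega(R)^{1+c_0}\qquad\text{whenever }R\geq r.
\end{equation}

\medskip
\noindent
Simplicity applied to lines says that $\sum_{j:\,\pi_jx\neq0}p_j>1$ for every $x\neq0$. By compactness of the sphere there are $c_0,c_1\in(0,1)$ such that for every $x\neq0$ the set $S(x)=\{j:|\pi_jx|\geq c_1|x|\}$ satisfies $\sum_{j\in S(x)}p_j\geq1+c_0$.

\medskip
\noindent
Let $\beta_j$ be the total weight of the tubes of colour $j$ which miss $B_R$. By \eqref{locset},
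$$1-\omega(R)\leq(1-\beta_j)^{p_j}\leq1-p_j\beta_j,$$
so $\beta_j\leq\omega(R)/p_j$. If a tube of colour $j$ meets $B_R$ and contains $x$, then $|\pi_jx|\leq\delta|x|+6R$. Thus if $\delta\leq c_1/2$, $A=12/c_1$ and $|x|>AR$, every tube through $x$ whose colour is in $S(x)$ misses $B_R$. Using \eqref{locset} again, for each set $S$ which occurs as some $S(x)$ we get
$$\mu\{x:|x|>AR,\ S(x)=S\}\leq\prod_{j\in S}\beta_j^{p_j}\leq C\omega(R)^{1+c_0}.$$
Summing over $S$ proves \eqref{tail}.

\medskip
\noindent
Fix $\omega_0\in(0,1/2)$ with $C_0\omega_0^{c_0}\leq1/2$, and let $R_0$ be the least radius of a closed ball of $\mu$-measure at least $1-\omega_0$. We translate and dilate the configuration, keeping the weights, so that this ball is centred at $0$ and $\max(R_0,r)=1$. Then $\omega(A^k)\leq2^{-k}\omega_0$ for all $k\geq0$, so the measures $\mu$ are tight. Since $\sigma_\gamma$ gives mass at most $C$ to any unit ball, every weighted configuration satisfies
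\begin{equation}\label{unif}
\int_{|x-y|\leq1}F_j\leq Cw(\Gamma_j)\qquad\text{for all }y.
\end{equation}
So we have a bad sequence with $\Theta(1,0)$ bounded. We pass to the subsequence given by Lemma~\ref{lemlimit}; by tightness $\bar\mu$ is a probability measure.

\medskip
\noindent
The function $\bar f_j(1,\cdot)$ depends only on $\pi_jx$, and its integral over $H_j$ is $\nu_j(H_j)\leq1$. By \eqref{BL},
$$1=\int\bar u(1,\cdot)\leq\int\bar G(1,\cdot)\leq1.$$
Hence $\bar u(1,\cdot)=\bar G(1,\cdot)$ and Lemma~\ref{lemequal} applies. In particular $\bar r=0$, so eventually $R_0=1$. No ball of radius $1/2$ then has $\mu$-measure as large as $1-\omega_0$, and therefore $\bar\mu$ is not a point mass.

\medskip
\noindent
By Lemma~\ref{lemalg} with $h_j=\log\bar f_j(1,\cdot)$, the probability density $P_1\bar\mu$ is an isotropic Gaussian. Taking Fourier transforms, $\bar\mu$ is Gaussian with some centre $y_0$ and covariance $sI$, and $s>0$ because it is not a point mass. By Lemma~\ref{lemequal},
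$$\nabla\log\bar f_j(t,y)=-\frac{\pi_j(y-y_0)}{s+t}\qquad(0<t\leq1).$$
At the point $(t_0,y_0)$, for $0<t_0\leq1$, we therefore have
$$\bar u=\bar G>0,\qquad\nabla\bar f_j=0,\qquad t_0\frac{\nabla^2\bar f_j}{\bar f_j}=-\frac{t_0}{s+t_0}\pi_j.$$
Choose $t_0$ so that these matrices have norm at most $\theta/2$. The rescalings $F_j(y_0+\sqrt{t_0}\,x)/f_j(t_0,y_0)$, with finitely many terms discarded, have all the properties required in Claim~\ref{claim1}.

\subsection{A stopping time}
We now prepare the proof of Claim~\ref{claim2}. Let $\eta\in(0,1/2)$ be a small constant, to be chosen in terms of the datum alone. Suppose that there is a sequence as in Claim~\ref{claim1} with $\theta=\eta^2$. Put $h_j=f_j-1$ and
$$Z(t,y)=\sum_j\big(h_j^2+t|\nabla h_j|^2+t^2|\nabla^2h_j|^2\big).$$
Then $Z(1,0)\leq m\eta^4<\eta^2$. By \eqref{unif}, $\Theta(1,0)$ is bounded along the sequence; let $\Lambda$ be a larger constant. We call $(t,y)$ \emph{admissible} if
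$$r^2\leq t\leq1,\qquad Z(t,y)\leq\eta^2,\qquad\Theta(t,y)\leq\Lambda.$$
At admissible points $1/2\leq f_j\leq3/2$.

\medskip
\noindent
Let $(Y_{1-s})_{0\leq s\leq1}$ be a standard Brownian motion in $\rr^d$ started at $0$, so that the parameter $t$ of $Y_t$ runs downwards from $1$. Let $\tau$ be the first, that is the largest, $t\leq1$ at which $Z(t,Y_t)=\eta^2$, or $\Theta(t,Y_t)=\Lambda$, or $t=r^2$. Then $(t,Y_t)$ is admissible for $\tau\leq t\leq1$. For a function $\phi$ of $(t,y)$ we write
$$[\phi]=\ee\,\phi(\tau,Y_\tau),\qquad\langle\phi\rangle=\ee\int_\tau^1\phi(t,Y_t)\,dt.$$
It\^o's formula reads
\begin{equation}\label{ito}
[\phi]+\langle(\partial_t-\tfrac12\Delta)\phi\rangle=\phi(1,0).
\end{equation}
For each fixed configuration, the functions to which we apply it are smooth and have bounded derivatives on the admissible set, so no question of integrability arises. If $k$ is a tensor-valued solution of the heat equation and $i\geq0$ is an integer, the choice $\phi=t^i|k|^2$ gives
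\begin{equation}\label{energy}
\big[t^i|k|^2\big]+i\big\langle t^{i-1}|k|^2\big\rangle=\big\langle t^i|\nabla k|^2\big\rangle+|k(1,0)|^2.
\end{equation}

\medskip
\noindent
We next choose $\Lambda$. If $\Theta(t,y)=\Lambda$ then $\Theta(t,z)\geq c\Lambda$ whenever $|z-y|\leq\sqrt t$. So at such $z$ the Hardy--Littlewood maximal function $\mathcal MF$ of $F=\sum F_j$ is at least $c\Lambda$. By the strong Markov property,
$$\mathbb P\big(\Theta(\tau,Y_\tau)=\Lambda\big)\leq C\,\mathbb P\big(\mathcal MF(Y_0)\geq c\Lambda\big)\leq\frac C\Lambda\sum_jw(\Gamma_j).$$
For the last step, $Y_0$ is a standard Gaussian, and by \eqref{unif} and the weak type $(1,1)$ inequality the set $\{\mathcal MF\geq c\Lambda\}$ has measure at most $C\Lambda^{-1}\sum w(\Gamma_j)$ in every unit ball. We fix $\Lambda$ so that, along the whole sequence,
\begin{equation}\label{quarter}
\mathbb P\big(\Theta(\tau,Y_\tau)=\Lambda\big)\leq1/4.
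\end{equation}

\begin{lem}\label{lemadm}
Let $Q=\sum_j(t|q_j|^2+t^2|\nabla q_j|^2)$.
\begin{enumerate}
\item[(a)] We have $u\leq G+o(1)$ uniformly on the admissible set.
\item[(b)] For every $\beta>0$ there is a $\beta'>0$ such that, far enough along the sequence, every admissible point with $G-u\leq\beta'$ satisfies $t>r^2$ and $Q\leq\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Take any subsequence, and an admissible point $(t,y)$ for each of its terms. The rescalings $F_j(y+\sqrt t\,x)$ form a bad sequence, with radii $r/\sqrt t\leq1$. Their values of $\Theta$, $u$, $G$ and $Q$ at $(1,0)$ are the original values at $(t,y)$. By Lemma~\ref{lemlimit} a further subsequence has a limit, with $\bar G(1,0)>0$ and $\bar u\leq\bar G$. This proves (a). If in addition $\limsup(G-u)\leq0$ at the chosen points, then $\bar u(1,0)=\bar G(1,0)$. Lemma~\ref{lemequal} and the convergence of derivatives then give $r/\sqrt t\to0$ and $Q\to0$. This proves (b).
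\end{proof}

\subsection{Establishing Claim~\ref{claim2}}
We shall estimate $[Z]$ from below and from above. The constants $C$ in what follows do not depend on $\eta$ or $\Lambda$. First, \eqref{energy} with $i=0$ and $k=h_j$ gives
\begin{equation}\label{grad}
\sum_j\langle|\nabla f_j|^2\rangle=\sum_j[h_j^2]\leq\eta^2.
\end{equation}

\medskip
\noindent
Derivatives of $f_j$ along $V_j$ are much smaller. Let $v\in V_j$ be a unit vector and let $\gamma$ be the sheet defined by $g$. For a test function $\psi$ we have $\int_{V_j}\partial_v\big(\psi(x+g(x))\big)\,dx=0$, which says that the vector measure $(v+\partial_vg)\sigma_\gamma$ is divergence free. Convolving with $\varphi_r$ and summing, we find that $\partial_vF_j=-\operatorname{div}X$ for a smooth vector field $X$ with $|X|\leq\delta F_j$. Thus $k=P_tX$ satisfies $\partial_vf_j=-\operatorname{div}k$ and $|k|\leq\delta f_j$. By \eqref{energy} with $i=0$,
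\begin{equation}\label{small}
\langle|\partial_vf_j|^2\rangle\leq d\,\langle|\nabla k|^2\rangle\leq d\,[|k|^2]\leq C\delta^2.
\end{equation}
This bound does not depend on the number of scales between $\tau$ and $1$.

\medskip
\noindent
Now apply \eqref{ito} to $G-u$ and use \eqref{heat}. Since $a_j-\pi_ja_j$ is the $V_j$-component of $\nabla f_j/f_j$, the last term of \eqref{heat} contributes $O(\delta)$, by \eqref{grad}, \eqref{small} and the Cauchy--Schwarz inequality. We obtain
$$[G-u]+\tfrac12\sum_jp_j\langle G|q_j|^2\rangle=G(1,0)-u(1,0)+O(\delta)=o(1).$$
By Lemma~\ref{lemadm}(a) it follows that $\big[|G-u|\big]=o(1)$ and that $\langle|q_j|^2\rangle=o(1)$. By Lemma~\ref{lemadm}(b), the probability that $\tau=r^2$ tends to zero, and $Q(\tau,Y_\tau)\to0$ in probability. As $Q\leq C$ at admissible points, we conclude that
\begin{equation}\label{qsmall}
[Q]+\sum_j\langle|q_j|^2\rangle=o(1).
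\end{equation}
Moreover, by \eqref{quarter}, the path is stopped by the condition $Z=\eta^2$ with probability at least $3/4-o(1)$. So eventually
\begin{equation}\label{lower}
[Z]\geq\eta^2/2.
\end{equation}

\medskip
\noindent
For the upper bound, add the identities \eqref{energy} for $k=\nabla^ih_j$ with $i=0,1,2$. The terms $\langle|\nabla h_j|^2\rangle$ cancel, leaving
$$[Z]+\sum_j\langle t|\nabla^2h_j|^2\rangle=\sum_j\langle t^2|\nabla^3h_j|^2\rangle+Z(1,0).$$
With $b_j=\nabla h_j-\pi_j\sum_lp_l\nabla h_l$, Lemma~\ref{lemalg} therefore gives
\begin{equation}\label{upper}
[Z]\leq C\sum_j\langle t^2|\nabla^2b_j|^2\rangle+m\eta^4.
\end{equation}
The $b_j$ also solve the heat equation. Using \eqref{energy} first with $i=2$ and $k=\nabla b_j$, and then with $i=1$ and $k=b_j$, we get
\begin{equation}\label{down}
\langle t^2|\nabla^2b_j|^2\rangle\leq\big[t^2|\nabla b_j|^2\big]+2\langle t|\nabla b_j|^2\rangle\leq\big[t^2|\nabla b_j|^2+2t|b_j|^2\big]+2\langle|b_j|^2\rangle.
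\end{equation}
It remains to compare $b_j$ with $q_j$. Their difference is a fixed linear function of the vectors $\nabla f_l-\nabla\log f_l=h_l\nabla h_l/f_l$. Hence at admissible points
$$|b_j-q_j|\leq C\eta\sum_l|\nabla f_l|\qquad\text{and}\qquad\sqrt t\,|b_j-q_j|+t\,|\nabla(b_j-q_j)|\leq C\eta^2.$$
By \eqref{grad} and \eqref{qsmall}, the right-hand side of \eqref{down} is at most $C\eta^4+o(1)$. Combining this with \eqref{lower} and \eqref{upper} we arrive at
$$\eta^2/2\leq C\eta^4+o(1),$$
which is impossible if $\eta$ was chosen small enough. This establishes Claim~\ref{claim2}, and with it Theorems~\ref{thmcore} and~\ref{thmmain}.\qed

\section{Proofs of Theorems~\ref{thmjoints} and~\ref{thmcolour}}\label{seccons}

\subsection{Counting multijoints}
Choose $\delta$ so that \eqref{tubes} holds for $2\delta$-sheets, and let $N_j(x)$ be the total weight of the sheets of colour $j$ through $x$. Let $J$ be a finite set. After a dilation the unit balls about the points of $J$ are disjoint, so for $2\delta$-sheets \eqref{tubes} gives
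\begin{equation}\label{withC}
\sum_{x\in J}\prod_jN_j(x)^{p_j}\leq C\prod_jw(\Gamma_j)^{p_j}.
\end{equation}

\medskip
\noindent
For $\delta$-sheets we remove the constant by taking tensor powers. Fix $k\geq1$. For small $s>0$ the map $(x_1,\dots,x_k)\mapsto\sum_is^ix_i$ is injective on $J^k$. If $\gamma_1,\dots,\gamma_k\in\Gamma_j$, then the difference $z$ of two points in the image of $\prod_i(J\cap\gamma_i)$ has the form $s^i(x-x')+O(s^{i+1})$ with $x\neq x'$ in $\gamma_i$. So $|\pi_jz|\leq2\delta|z-\pi_jz|$ when $s$ is small. By Kirszbraun's theorem this image lies on a $2\delta$-sheet, to which we give the weight $\prod_iw(\gamma_i)$. Applying \eqref{withC} to these sheets and to the image of $J^k$ gives
$$\Big(\sum_{x\in J}\prod_jN_j(x)^{p_j}\Big)^k\leq C\Big(\prod_jw(\Gamma_j)^{p_j}\Big)^k.$$
Since $k$ and $J$ are arbitrary, Theorem~\ref{thmjoints} follows.\qed

\subsection{Colouring and factorisation}
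Take $L_j=\pi_j$ and $p_j=p=d/(d^2-1)$ for $1\leq j\leq d+1$. Then $\sum p_jd_j=d$. A subspace $W$ of dimension $k$ with $0<k<d$ contains at most $k$ of the $e_j$, so $\sum p\dim\pi_jW\geq pdk>k$. The datum is therefore simple, and we take $\delta$ from Theorem~\ref{thmjoints}.

\medskip
\noindent
Write $x\preceq_jy$ if $|\pi_j(y-x)|\leq\delta\,(y-x)\cdot e_j$. This is a partial order. Its finite chains are exactly the finite subsets of $\delta$-curves of colour $j$, and each of its antichains lies on the graph of a $\delta^{-1}$-Lipschitz function $H_j\to V_j$. Let $n_j$ be the size of the largest $\preceq_j$-antichain in $J$. By Dilworth's theorem $J$ is the union of $n_j$ chains, so it is covered by $n_j$ curves of colour $j$. Theorem~\ref{thmjoints} gives
$$|J|\leq\prod_jn_j^{p}\leq\big(\max_jn_j\big)^{d/(d-1)}.$$
Thus for some $j$ there is a $\preceq_j$-antichain with at least $|J|^{1-1/d}$ points. We give these points colour $j$, remove them, and repeat. Since $(N-N^{1-1/d})^{1/d}\leq N^{1/d}-1/d$ for $N\geq1$, the set is exhausted in at most $d|J|^{1/d}$ steps. This proves (a). It also proves (b), because a $\delta$-curve of colour $j$ meets each $\preceq_j$-antichain at most once.

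\medskip
\noindent
Part (c) is an instance of the duality principle of \cite{CHV}, and we give the short argument. We may assume that $M>0$ on $J$. Let $\mathcal K_j$ be the convex hull of the characteristic functions of the $\preceq_j$-chains in $J$. For $0<\rho\leq1/(d+1)$ put
$$A_\rho=\max\Big\{\sum_{x\in J}M(x)\prod_jN_j(x)^\rho:N_j\in\mathcal K_j\Big\}.$$
This is continuous in $\rho$, and $A_{1/(d+1)}\leq\|M\|_d$ by H\"older's inequality and Theorem~\ref{thmjoints}. If $\rho<1/(d+1)$, a maximiser has $N_j(x)>0$ for all $j$ and $x$. Indeed, otherwise replacing every $N_i$ by $(1-s)N_i+s\chi_{\{x\}}$ would gain at least $M(x)s^{\rho(d+1)}$ and lose only $O(s)$. Set
$$S_j=\frac M{N_j}\prod_iN_i^\rho.$$
As $N_i\leq1$, we have $\prod_jS_j^{1/(d+1)}\geq M$. Moving $N_j$ towards the characteristic function of a chain and differentiating shows that the sum of $S_j$ over that chain is at most $A_\rho$. In particular $S_j\leq A_\rho$ pointwise, and we obtain (c) by letting $\rho\to1/(d+1)$ along a subsequence.\qed

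\begin{remark}
Apart from the normalisation \eqref{geom}, simplicity enters the proof of Theorem~\ref{thmmain} in two places, namely \eqref{tail} and Lemma~\ref{lemalg}. We do not know exactly which non-simple data satisfy the conclusion. Since the argument uses compactness, it also gives no explicit value of $\delta$.
\end{remark}

\end{document}
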